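\documentclass[1p,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\begin{frontmatter}
\title{\textbf{Domino Tilings and Urban Renewal in a Random Environment}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that domino tilings with stationary ergodic random weights, in particular with i.i.d.\ weights, have a deterministic limit shape. The main point is that the quenched surface tension is strictly convex. Moreover, by following random weights through repeated subgraph replacements, we prove a hydrodynamic limit for domino shuffling with Gamma weights. This identifies the limit shape of the Gamma-disordered Aztec diamond with a solution of a first-order equation.
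\end{abstract}
\end{frontmatter}

\section{Introduction}

A \emph{domino tiling} of a region on the square lattice is a partition of its unit squares into adjacent pairs, that is, a perfect matching of the dual graph. Thurston \cite{Th} encoded tilings by integer-valued \emph{height functions}. When the region is large, the height function of a uniformly random tiling obeys a law of large numbers.

\begin{thm}[Cohn, Kenyon and Propp \cite{CKP}]\label{ckp}
Suppose that a sequence of tileable simply connected regions converges, after rescaling, to a domain $D$ with piecewise smooth boundary, and that the rescaled boundary heights converge. Then the rescaled height function of a uniformly random tiling converges in probability to the unique minimizer of $\int_D\sigma_0(\nabla u)$ with these boundary values, where $\sigma_0$ is an explicit convex function.
\end{thm}

The minimizer is called the \emph{limit shape}, and $\sigma_0$ the \emph{surface tension}. Kenyon, Okounkov and Sheffield \cite{KOS} found the surface tension for all periodic weights on the dominoes. It is strictly convex, which also follows from Sheffield's general theory \cite{Sh}.

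We now let the weights be random. This is a standard model of a disordered surface in physics; see, for example, \cite{ZLH}. Bufetov, Petrov and Zografos \cite{BPZ} found limit shapes of Aztec diamonds whose random weights vary in only one direction, and Moulard and Toninelli \cite{MT} studied layered weights on the whole lattice. Duits and Van Peski \cite{DVP} introduced independent Gamma weights, and determined the free energy of the Aztec diamond and the order of the fluctuations of its turning points. Krieger, Menz and Tassy \cite{KMT} proved a variational principle for a related height model in a random potential. To our knowledge, the counterpart of Theorem \ref{ckp} has remained open for random weights that are independent in both directions, the Gamma weights included. Subadditivity gives a convex surface tension, but convexity alone does not single out a minimizer.

We prove this counterpart for every stationary ergodic environment with integrable logarithms (Theorems \ref{convex} and \ref{shape}). The surface tension of a periodic environment satisfies a Monge--Amp\`ere inequality whose constant depends neither on the weights nor on the period. The inequality therefore survives when the period tends to infinity, and in two dimensions it forces strict convexity.

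We also investigate the dynamics that generates these tilings. In his enumeration of double Aztec rectangles, Lai \cite{Lai} applies urban renewal to all cells of a graph at once and then rescales the weights at vertices, so that the new weights belong to the same family as the old ones and the replacement can be repeated. We use this replacement with the Gamma family. It acts on matchings as domino shuffling \cite{EKLP,Pr}, which can be viewed as the growth of a random surface. Zhang \cite{Zh} proved a hydrodynamic limit of this growth for certain deterministic weights, and Chhita and Toninelli \cite{CT} studied its speed for periodic weights. We prove the hydrodynamic limit for Gamma weights (Theorem \ref{hydro}). The replacement supplies stationary surfaces of every interior slope, and strict convexity shows that they are flat.

\section{Height functions, shuffling, and the statement of main results}

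It is convenient to turn the lattice by $45^\circ$. Let $G$ be the graph whose vertices are the points $(p,q)\in\Z^2$ with $p+q$ odd, two of them being adjacent if they differ by $(\pm1,\pm1)$. Its perfect matchings are the domino tilings of the plane. We identify the faces of $G$ with their centers, which form the set $\Lambda$ of points with $p+q$ even. A face is \emph{even} or \emph{odd} according to the parity of $p$. Its four edges are called NE, NW, SW and SE.

A \emph{height function} is a map $h:\Lambda\to\Z$ with $h(0)\in4\Z$ such that, for every even face $x$,
\begin{equation}\label{height}
h(x\pm(1,1))-h(x)\in\{-1,3\},\qquad h(x\pm(1,-1))-h(x)\in\{1,-3\}.
\end{equation}
The edges across which $h$ jumps by $\pm3$ form a perfect matching, which determines $h$ up to a multiple of $4$.

Put $\|(p,q)\|=|p|+|q|$ and $N=[-1,1]^2$. Let $\Lip$ be the set of functions $u:\R^2\to\R$ with $|u(x)-u(y)|\le\|x-y\|$, so that $\nabla u\in N$ almost everywhere. Write $u_L(x)=Lu(x/L)$. Height functions $h_L$ \emph{converge} to $u$ if $h_L-u_L=o(L)$ uniformly on $LK\cap\Lambda$ for each bounded $K$. We use three standard facts (see \cite{Th,CKP}).
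\begin{enumerate}
\item[(H1)] The residue of $h(x)$ modulo $4$ does not depend on $h$. The maximum and the minimum of two height functions are height functions.
\item[(H2)] The quantity $d(x,y)=\max_h(h(y)-h(x))$ differs from $\|x-y\|$ by at most $1$. A function $f$ on $A\subset\Lambda$ with the correct residues and with $f(y)-f(x)\le d(x,y)$ extends to a height function. Its largest extension is $\min_{x\in A}(f(x)+d(x,\cdot))$.
\item[(H3)] Each $u\in\Lip$ has a \emph{rounding}, a height function $h$ with $u-1\le h\le u+4$. It is given by the formula in (H2), with $f$ equal to $u$ rounded up to the correct residues.
\end{enumerate}

An \emph{environment} is a family $\omega=(\omega_e)$ of positive random edge weights whose law is invariant and ergodic under translations by $2\Z^2$, with $\E|\log\omega_e|<\infty$ for all $e$.

For bounded $A\subset\R^2$, let $\mathcal E(A)$ be the set of edges with midpoint in $A$, and let $\Lambda(A)$ be the set of faces bordering these edges. A \emph{pattern} on $A$ is the intersection of $\mathcal E(A)$ with a perfect matching of $G$. Its weight $\wt$ is the product of its edge weights.

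An \emph{even rectangle} is a closed axis-parallel rectangle with corners in $2\Z^2$. A pattern on an even rectangle $A$ determines $h$ on $\Lambda(A)$ up to a constant. Hence it determines
\[
J=2\sum_x\big(h(x+(2,0))-h(x),\ h(x+(0,2))-h(x)\big),
\]
where $x$ runs over the lower left corners of the $2\times2$ squares that make up $A$. This is a discrete form of $\int_A\nabla h$, and $J/|A|\in N$, where $|A|$ denotes area. For $B\in\R^2$ put
\[
Y(A,B)=\sum_{\text{patterns on }A}\wt\cdot e^{B\cdot J}.
\]
A \emph{rational square} is an axis-parallel square $Q$ with rational corners. We denote by $Q^L$ the largest even rectangle in $LQ$. The subdifferential of a convex function $f$ is denoted by $\partial f$.

\begin{thm}\label{convex}
For every environment there is a deterministic convex function $F$ such that, almost surely, for all $B$ and all rational squares $Q$,
\begin{equation}\label{free}
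\lim_{L\to\infty}L^{-2}\log Y(Q^L,B)=|Q|F(B).
\end{equation}
The function $F$ is continuously differentiable on $\R^2$. The surface tension
$\sigma(\rho)=\sup_B(B\cdot\rho-F(B))$
is continuous on $N$ and strictly convex in its interior. For every compact set $X$ in the interior of $N$,
\begin{equation}\label{MAsigma}
|\partial\sigma(X)|\ge\frac{\pi^2}{256}\,|X|.
\end{equation}
\end{thm}

Next, let $D$ be a bounded open set that is the interior of its closure and whose boundary has measure zero. Fix $u_0\in\Lip$, and let $\mathcal A$ be the set of $u\in\Lip$ equal to $u_0$ outside $D$. Denote by $u^-$ and $u^+$ the least and greatest elements of $\mathcal A$. We assume that the boundary values force the height nowhere, that is, $u^-<u^+$ in $D$. Put $I_D(u)=\int_D\sigma(\nabla u)$.

Let $D_L\subset\Lambda$ agree with $LD\cap\Lambda$ except within distance $o(L)$ of the boundary of $LD$. Let $g_L$ be height functions with $g_L-(u_0)_L=o(L)$ uniformly outside $D_L$. A height function is \emph{admissible} if it equals $g_L$ outside $D_L$. Its weight is the product of $\omega_e$ over its matched edges that border a face of $D_L$. Let $Z_L$ be the total weight, and let $\mu_L^\omega$ be the corresponding probability measure.

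\begin{thm}\label{shape}
For every environment, $I_D$ has a unique minimizer $u^*$ in $\mathcal A$. Almost surely, $L^{-2}\log Z_L\to-I_D(u^*)$, and for every $\varepsilon>0$,
\[
\limsup_{L\to\infty}L^{-2}\log\mu_L^\omega\Big(\max_{D_L}|h-u^*_L|>\varepsilon L\Big)<0 .
\]
\end{thm}

For example, the Aztec diamond of order $n$ is the part of $G$ in $[-n,n]^2$, which we shift by $(1,1)$ when $n$ is odd. Here $L=n$, $D=(-1,1)^2$, and $u_0=-pq$ on $\overline D$ (see Lemma \ref{aztec}). The gradient of $-pq$ on $D$ lies in the interior of $N$, so $u^-<u^+$. Thus the Aztec diamond has a deterministic limit shape in every environment.

Finally, we define shuffling with Gamma weights. Fix $\alpha,\beta>0$. At time $t=0,1,2,\dots$, the faces $x\equiv(t,t)\pmod 2$ are \emph{active}. Each edge borders exactly one active face. The NW and SW edges of an active face $x$ have weights $a_t(x)$ and $b_t(x)$, and its other two edges have weight $1$. At time $0$ all these variables are independent, with $a_0(x)\sim\mathrm{Gamma}(\alpha)$ and $b_0(x)\sim\mathrm{Gamma}(\beta)$, both of scale $1$. This is the \emph{Gamma environment} of \cite{DVP}. With $\Delta_t=a_t+b_t$, the weights evolve by
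\begin{equation}\label{weights}
\begin{aligned}
a_{t+1}(x+(1,-1))&=a_t(x)\,\Delta_t(x+(2,0))/\Delta_t(x),\\
b_{t+1}(x+(1,1))&=b_t(x)\,\Delta_t(x+(2,0))/\Delta_t(x).
\end{aligned}
\end{equation}
Let $\eta_t(x)$ be uniform variables on $[0,1]$, independent of each other and of the weights. We call them \emph{coins}. Starting from a height function $h_0$, we leave the inactive heights unchanged at each step. For active $x$ we set $h_{t+1}(x)=U$ if $\eta_t(x)<b_t(x)/\Delta_t(x)$, and $h_{t+1}(x)=V$ otherwise, where
\begin{equation}\label{rule}
\begin{aligned}
U&=\min\{h_t(x\pm(1,1))+3,\ h_t(x\pm(1,-1))+1\},\\
V&=\max\{h_t(x\pm(1,1))-1,\ h_t(x\pm(1,-1))-3\}.
\end{aligned}
\end{equation}

\begin{thm}\label{hydro}
There is a Lipschitz function $v:N\to\R$, depending only on $\alpha$ and $\beta$, with the following property. Suppose that the initial height functions $h_0=h_0^L$ converge to $u_0\in\Lip$. Let $u$ be the Lipschitz viscosity solution of
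\begin{equation}\label{HJ}
\partial_tu=v(\nabla u),\qquad u(0,\cdot)=u_0,
\end{equation}
with $v$ extended to a Lipschitz function on $\R^2$. Then for every $R>0$,
\[
\max_{t\le RL,\ \|x\|\le RL}\big|L^{-1}h_t(x)-u(t/L,x/L)\big|\to0\quad\text{in probability}.
\]
\end{thm}

\begin{cor}\label{gammaaztec}
The limit shape of the Aztec diamond in the Gamma environment is the restriction to $[-1,1]^2$ of $u(1,\cdot)$, where $u$ solves \eqref{HJ} with $u_0=|p|-|q|$.
\end{cor}

We do not obtain formulas for $\sigma$ or $v$, and we do not study fluctuations.

The remaining sections are arranged as follows. Section 3 presents the subgraph replacements behind \eqref{weights} and \eqref{rule}. Section 4 compares weighted rectangles with weighted tori and proves Theorem \ref{convex}. Section 5 deduces Theorem \ref{shape}. Section 6 combines the replacements with the estimates of Section 4 to prove Theorem \ref{hydro} and its corollary.

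\section{Subgraph replacements}

For $L\in4\Z$, consider the torus $G/L\Z^2$, whose edges receive the weights of $\mathcal E([0,L]^2)$. Its perfect matchings correspond to height functions with
\[
h(x+Lk)=h(x)+L\rho\cdot k\qquad(k\in\Z^2),
\]
where the \emph{slope} $\rho$ lies in $N_L=N\cap(4/L)\Z^2$. Every such slope occurs, by (H3). Let $T_L(\rho)$ be the total weight of the matchings of slope $\rho$. The \emph{torus measure of slope $\rho$} chooses one of them with probability proportional to its weight.

We need two replacement rules (see \cite{Pr} and \cite[Section 3]{Lai}). The \emph{star rule} multiplies the weights of all edges at one vertex by a positive constant. It clearly preserves the torus measures. The second rule is \emph{urban renewal}, applied to all active faces at once. For each active face put
\[
\Delta=\omega_{\rm NE}\omega_{\rm SW}+\omega_{\rm NW}\omega_{\rm SE},
\]
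and give each edge of the face the old weight of the opposite edge divided by $\Delta$. The next lemma is the torus form of Propp's generalized shuffling \cite{Pr}.

\begin{lem}[Renewal Lemma]\label{renewal}
For each $t$, the function $h_t(\cdot+(t,t))+t$ is a height function, and $|h_{t+1}-h_t|\le2$. Suppose that the weights and the coins are $L$-periodic. If $h_t$ has the torus measure of slope $\rho$ for the weights of time $t$, then $h_{t+1}$ has the torus measure of slope $\rho$ for the weights of time $t+1$.
\end{lem}

\begin{proof}
By translation we may take $t=0$. The first claim for $h_1$ says that it satisfies \eqref{height} at each even face with the two sets $\{-1,3\}$ and $\{1,-3\}$ interchanged.

In a function of either type, odd faces that differ by $(2,0)$ or $(0,2)$ have heights that differ by exactly $2$. Fix heights on the odd faces with this property and with the correct residues. They can be completed to a function of either type, independently at each even face $x$. Put $A^\pm=h(x\pm(1,1))$ and $C^\pm=h(x\pm(1,-1))$. The table lists the matched edges of $x$ in the old and new completions, and their total weight before and after urban renewal.
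\[
\begin{array}{l|l|l|c|c}
&\text{old edges}&\text{new edges}&\text{before}&\text{after}\\\hline
A^+=A^-=C^\pm+2&\text{either opposite pair}&\text{none}&\Delta&1\\
A^+=A^-=C^\pm-2&\text{none}&\text{either opposite pair}&1&1/\Delta\\
\text{otherwise}&\text{one edge }e&\text{the opposite edge}&\omega_e&\omega_e/\Delta
\end{array}
\]
In the first and third rows the new height is $U=V$. In the second row it is $U$ for the pair NE, SW and $V$ for the other pair. In all cases the height changes by $2$.

The ratio of the last two columns is always $\Delta$. So the odd heights have the same law before and after urban renewal. In the second row, the pair NE, SW has conditional probability $\omega_{\rm NE}\omega_{\rm SW}/\Delta=b_0(x)/\Delta_0(x)$. Thus \eqref{rule} samples the torus measure for the renewed weights. The slope is unchanged because the odd heights are.

The renewed NW, SW, NE and SE edges of $x$ have weights $1/\Delta_0(x)$, $1/\Delta_0(x)$, $b_0(x)/\Delta_0(x)$ and $a_0(x)/\Delta_0(x)$. Apply the star rule with factor $\Delta_0(x)$ at the vertex $x-(1,0)$, for every even $x$. The NW and SW edges of $x$ get weight $1$, and its SE and NE edges get the two weights in \eqref{weights}. These two edges are the NW edge of $x+(1,-1)$ and the SW edge of $x+(1,1)$, as required.
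\end{proof}

The following property of the Gamma family is due to Duits and Van Peski \cite{DVP}.

\begin{lem}[Gamma Lemma]\label{gamma}
On the plane and on each torus, the weights of time $t$, translated by $(t,t)$, have the same law as those of time $0$.
\end{lem}

\begin{proof}
The ratios $a_0(x)/\Delta_0(x)$ and the sums $\Delta_0(x)$ are all independent, with laws $\mathrm{Beta}(\alpha,\beta)$ and $\mathrm{Gamma}(\alpha+\beta)$. The recursion \eqref{weights} combines each ratio with the sum from the next face. It therefore produces independent pairs with the law of $(a_0(x),b_0(x))$. Now iterate.
\end{proof}

\begin{lem}[Comparison Lemma]\label{compare}
The value $h_{t+s}(x)$ depends only on the heights and weights of time $t$, and on the subsequent coins, in the square $x+[-s,s]^2$. If two runs share these weights and coins, and $h_t\le h'_t+c$ in that square, then $h_{t+s}(x)\le h'_{t+s}(x)+c$.
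\end{lem}

\begin{proof}
Both \eqref{weights} and \eqref{rule} involve only neighboring faces. The expressions $U$ and $V$ are increasing in the heights and commute with adding a constant.
\end{proof}

We end this section by locating the Aztec diamond in the plane dynamics. For $s\ge0$, define $W_s$ on the set $\max(|p|,|q|)\ge s$ by
\[
W_s(p,q)=\begin{cases}
p-q-s&\text{if }p\ge s,\ q\ge-s,\\
-p-q+s&\text{if }p\le s,\ q\ge s,\\
-p+q-s&\text{if }p\le-s,\ q\le s,\\
p+q+s&\text{if }p\ge-s,\ q\le-s.
\end{cases}
\]
Thus $W_0=|p|-|q|$, and for $s>0$ we have $W_s=-pq/s$ on the boundary of $[-s,s]^2$.

\begin{lem}\label{aztec}
Let $h_0$ equal $W_0$ on the even faces and $W_1$ on the odd faces. Then the matching of $h_n$ restricts to a perfect matching of the part of $G$ in $[-n,n]^2$. Given the weights, its probability is proportional to its weight at time $n$.
\end{lem}

\begin{proof}
One checks \eqref{height} for $h_0$ in each quadrant. We claim that $h_n=W_n$ on the active faces with $\max(|p|,|q|)\ge n$, and $h_n=W_{n+1}$ on the inactive faces with $\max(|p|,|q|)\ge n+1$. Indeed, let $x$ be active with $\max(|p|,|q|)\ge n+2$. Its four neighbors lie in one linear piece of $W_{n+1}$, and \eqref{rule} gives $U=V=W_{n+2}(x)$. The claim follows by induction.

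Across each edge of $\mathcal E([-n-1,n+1]^2)\setminus\mathcal E([-n,n]^2)$, the heights $W_n$ and $W_{n+1}$ differ by $1$. So these edges are unmatched at time $n$, which proves the first assertion. By the table in Lemma \ref{renewal}, the step in the active faces of $[-n,n]^2$ is then exactly generalized shuffling. That algorithm carries the weighted measure on the diamond of order $n$ to the measure for the renewed weights on the diamond of order $n+1$ \cite{Pr}.
\end{proof}

\section{Weighted rectangles and tori}

Put
\[
\xi(A)=\sum_{e\in\mathcal E(A)}(\log2+|\log\omega_e|),\qquad m=\tfrac14\,\E\,\xi([0,2]^2).
\]
We use the subadditive ergodic theorem \cite{AK,LM} in the following form. Let $S(A)$ be integrable random variables, indexed by even rectangles and covariant under $2\Z^2$. Suppose that $S(A)\le\sum S(A_i)$ whenever $A$ is cut into even rectangles $A_i$, and that $c=\inf_A\E S(A)/|A|$ is finite. Then $L^{-2}S(Q^L)\to c|Q|$ almost surely, for each square $Q$.

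This applies to $\xi$. It also applies to $\log Y(\cdot,B)$, because $J$ is additive and a pattern is determined by its restrictions to the $A_i$. We obtain \eqref{free} for rational $B$, and then for all $B$ by equicontinuity. The limit $F$ is convex.

The four roundings of $\pm p\pm q$ have $J/|A|$ at the corners of $N$. Hence $\big|\log Y(A,B)-\|B\||A|\big|\le\xi(A)$, and so $\big|F(B)-\|B\|\big|\le m$. Thus $|\sigma|\le m$ on $N$, and $\sigma=+\infty$ elsewhere. A finite lower semicontinuous convex function on a polygon is continuous \cite[Theorem 10.2]{Ro}, so $\sigma$ is continuous on $N$. Since $\sigma$ is convex, $I_D$ is lower semicontinuous under uniform convergence in $\Lip$.

For the rest of this section and the next, fix $\omega$ for which all these limits hold. Then $L^{-2}\xi(LD)\to m|D|$ for each bounded set $D$ whose boundary has measure zero. In particular, the edges within distance $o(L)$ of the boundary of $LD$ change our sums by a factor $e^{o(L^2)}$, and we will ignore them.

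For $u\in\Lip$ and $K\ge5$, let $Z(A;u,K)$ be the total weight of the patterns on $A$ that come from some height function with $\osc_{\Lambda(A)}(h-u)\le K$. Here $\osc$ is the maximum minus the minimum. By (H3) this sum is not empty, and $|\log Z(A;u,K)|\le\xi(A)$. For disjoint sets $A_i\subset A$, restriction of patterns gives
\begin{equation}\label{cut}
\log Z(A;u,K)\le\sum_i\log Z(A_i;u,K)+\xi\Big(A\setminus\bigcup_iA_i\Big).
\end{equation}
The next lemma goes in the other direction. We pull the squares of a grid apart, which leaves room to join any patterns on them, even at extreme slopes.

\begin{lem}[Gluing Lemma]\label{glue}
Let $R\ge\ell\ge\gamma\ge20$ and $u\in\Lip$. For $k\in\Z^2$ put $Q_k=(\ell+\gamma)k+[0,\ell)^2$ and $u^k(x)=u(x-\gamma k)$.

(a) There is an absolute constant $C$ such that, for $A\subset[-R,R]^2$,
\[
\log Z(A;u,C\gamma R/\ell)\ge\sum_{Q_k\subset A}\log Z(Q_k;u^k,\gamma/2)-\xi\Big(A\setminus\bigcup_{Q_k\subset A}Q_k\Big).
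\]

(b) If $L=\ell+\gamma\in4\Z$, $\rho\in N$ and $\ell\rho\in(4\Z)^2$, then
\[
\log T_L(\ell\rho/L)\ge\log Z(Q_0;\rho\cdot x,\gamma/2)-\xi([0,L]^2\setminus Q_0).
\]
\end{lem}

\begin{proof}
(a) For each $Q_k\subset A$, choose a pattern counted by $Z(Q_k;u^k,\gamma/2)$. It comes from a height function $h_k$ with $|h_k-u^k|\le\gamma/4+2$ on $\Lambda(Q_k)$. For the other $k$, let $h_k$ be the rounding of $u^k$, which satisfies the same bound.

If $x\in Q_k$ and $y\in Q_{k'}$, then a comparison in each coordinate gives
\[
\|(x-\gamma k)-(y-\gamma k')\|=\|x-y\|-\gamma\|k-k'\|.
\]
Each face of $\Lambda(Q_k)$ is within distance $1$ of $Q_k$. So for $k\ne k'$, $x\in\Lambda(Q_k)$ and $y\in\Lambda(Q_{k'})$,
\[
|h_k(x)-h_{k'}(y)|\le\|x-y\|-\gamma+4+\gamma/2+4\le\|x-y\|-1.
\]
By (H2), the restrictions of the $h_k$ to the sets $\Lambda(Q_k)$ have a common extension $h$. Each face of $\Lambda(A)$ is within distance $O(\gamma)$ of some $\Lambda(Q_k)$ with $\|k\|=O(R/\ell)$. Hence $|h-u|=O(\gamma R/\ell)$ on $\Lambda(A)$. Different choices give different patterns on $A$, and the $\xi$ term accounts for the remaining edges.

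(b) Take $u=\rho\cdot x$, choose $h_0$ as above, and put $h_k(x)=h_0(x-Lk)+\ell\rho\cdot k$. These functions have the correct residues and satisfy the same bounds. Their largest common extension satisfies $h(x+Lk)=h(x)+\ell\rho\cdot k$.
\end{proof}

\begin{lem}\label{upper}
Let $D$ be a bounded set whose boundary has measure zero. Let $\mathcal H_L$ be sets of height functions, and let $\mathcal C\subset\Lip$ be compact for locally uniform convergence. Suppose that, up to additive constants, $\mathcal C$ contains all subsequential limits of sequences $h_L\in\mathcal H_L$. Then the total weight of the patterns on $LD$ induced by $\mathcal H_L$ is at most
\[
\exp\Big(-L^2\min_{\mathcal C}I_D+o(L^2)\Big).
\]
If $D$ is a rational square and the patterns on $D^L$ are weighted by $\wt\cdot e^{B\cdot J}$, the same holds with $I_D(u)-\int_DB\cdot\nabla u$ in place of $I_D(u)$.
\end{lem}

\begin{proof}
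Fix $u\in\Lip$ and a rational square $P$, and let $\rho_P$ be the average of $\nabla u$ over $P$. If $\osc(h-u_L)\le\varepsilon L$ on $\Lambda(LP)$, then the sum defining $J$ on $P^L$ telescopes, and
\begin{equation}\label{Jclose}
J=L^2\big(|P|\rho_P+O(\varepsilon)+o(1)\big).
\end{equation}
Therefore \eqref{free} gives, for every $B$,
\[
\lim_{\varepsilon\to0}\limsup_{L\to\infty}L^{-2}\log Z(LP;u_L,\varepsilon L)\le|P|\,(F(B)-B\cdot\rho_P).
\]
The infimum of the right side over $B$ is $-|P|\sigma(\rho_P)$. Apply \eqref{cut} to the squares of a grid of rational mesh $s$ that lie in $D$, and let $s\to0$. By Lebesgue's differentiation theorem and the continuity of $\sigma$,
\begin{equation}\label{localupper}
\lim_{\varepsilon\to0}\limsup_{L\to\infty}L^{-2}\log Z(LD;u_L,\varepsilon L)\le-I_D(u).
\end{equation}

Given $\delta>0$, choose for each $u\in\mathcal C$ an $\varepsilon(u)$ for which the upper limit in \eqref{localupper} is at most $-I_D(u)+\delta$. Finitely many of the sets $\{f:\osc_D(f-u)<\varepsilon(u)/2\}$ cover $\mathcal C$. By (H2) and the Arzel\`a--Ascoli theorem, for large $L$ every pattern induced by $\mathcal H_L$ is counted by one of the corresponding sums $Z(LD;u_L,\varepsilon(u)L)$. This proves the first statement. The second follows in the same way, using \eqref{Jclose}.
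\end{proof}

We call $\rho\in N$ \emph{attained} if, for all rational squares $Q$ and all $\varepsilon>0$,
\begin{equation}\label{attained}
\liminf_{L\to\infty}L^{-2}\log Z(LQ;\rho\cdot x,\varepsilon L)\ge-|Q|\sigma(\rho).
\end{equation}

\begin{lem}\label{flat}
Suppose that $F$ is differentiable at $B$, and let $\rho=\nabla F(B)$. Let $Y^\varepsilon(Q^L,B)$ be the part of $Y(Q^L,B)$ coming from patterns with $\osc(h-\rho\cdot x)>\varepsilon L$. Then there is a deterministic $c=c(Q,B,\varepsilon)>0$ with
\[
\limsup_{L\to\infty}L^{-2}\log Y^\varepsilon(Q^L,B)\le|Q|F(B)-c.
\]
Moreover, $\rho$ is attained.
\end{lem}

\begin{proof}
We have $B\cdot\rho'-\sigma(\rho')\le F(B)$, with equality only for $\rho'=\rho$. So the upper semicontinuous functional $\int_Q(B\cdot\nabla u-\sigma(\nabla u))$ is strictly less than $|Q|F(B)$ on the compact set $\{u:u(0)=0,\ \osc_Q(u-\rho\cdot x)\ge\varepsilon\}$. Lemma \ref{upper} gives the first claim.

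Hence, for each $\varepsilon'\le\varepsilon$, the patterns with oscillation at most $\varepsilon'L$ carry a fraction $1-o(1)$ of $Y(Q^L,B)$. By \eqref{Jclose}, the left side of \eqref{attained} is at least $|Q|(F(B)-B\cdot\rho)-O(\varepsilon')$. Since $F(B)-B\cdot\rho=-\sigma(\rho)$, it remains to let $\varepsilon'\to0$.
\end{proof}

We now pass to the torus. Let $\rho$ be attained and let $\delta\in(0,1/2)$ be rational. Take $\rho'_L\in N$ with $\rho'_L\to\rho$ and $(1-\delta)\rho'_L\in N_L$. Apply Lemma \ref{glue}(b) with $\gamma=\delta L$. For large $L$ we have $Z(Q_0;\rho'_L\cdot x,\gamma/2)\ge Z(Q_0;\rho\cdot x,\gamma/4)$, so
\begin{equation}\label{toruslower}
\liminf_{L\to\infty}L^{-2}\log T_L((1-\delta)\rho'_L)\ge-\sigma(\rho)-4m\delta.
\end{equation}

\begin{lem}\label{torus}
Put $\widehat T_L(B)=\sum_{\rho\in N_L}T_L(\rho)e^{L^2B\cdot\rho}$. Then $L^{-2}\log\widehat T_L(B)\to F(B)$ for all $B$.
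\end{lem}

\begin{proof}
A matching of the torus of slope $\rho$ gives a pattern on $[0,L]^2$ with $J=L^2\rho$. So $\widehat T_L(B)\le Y([0,L]^2,B)$. If $F$ is differentiable at $B$, the matching lower bound follows from Lemma \ref{flat} and \eqref{toruslower} by letting $\delta\to0$. Such points $B$ are dense, and all the functions involved are $1$-Lipschitz.
\end{proof}

The next theorem is the input from the periodic theory.

\begin{thm}[\cite{KOS,MR,PR}]\label{harnack}
For any positive weights on $G/L\Z^2$, there is a choice of signs for which
\[
P(z_1,z_2)=\sum_{\rho\in N_L}\pm T_L(\rho)\,z_1^{L\rho_1/4}z_2^{L\rho_2/4}
\]
defines a (possibly singular) Harnack curve. Let $\mathcal R(y_1,y_2)$ be the Ronkin function of $P$, that is, the average of $\log|P|$ over $|z_1|=e^{y_1}$, $|z_2|=e^{y_2}$. Then $\mathcal R$ is convex, and its Monge--Amp\`ere measure is $\pi^{-2}$ times Lebesgue measure on the amoeba of $P$. In particular, $|\partial\mathcal R(X)|\le\pi^{-2}|X|$ for all Borel sets $X$.
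\end{thm}

\begin{proof}[Proof of Theorem \ref{convex}]
It remains to prove \eqref{MAsigma}, differentiability and strict convexity.

On the torus of integration, $|P|$ is at most the sum of the absolute values of its terms. By Mahler's inequality \cite{Ma}, each term is at most $2^Le^{\mathcal R}$ in absolute value, since $P$ has width at most $L/2$ in each variable. Thus $\mathcal R(4LB)=\log\widehat T_L(B)+O(L)$. By Lemma \ref{torus}, the convex functions $F_L(B)=L^{-2}\mathcal R(4LB)$ converge to $F$.

Rescaling Theorem \ref{harnack} gives $|\partial F_L(X)|\le\kappa|X|$, where $\kappa=256/\pi^2$ does not depend on $L$. Monge--Amp\`ere measures converge weakly when convex functions converge \cite[Section 1.2]{Gu}. Hence $|\partial F(X)|\le\kappa|X|$ for all Borel sets $X$. A compact set $X$ in the interior of $N$ satisfies $X\subset\partial F(\partial\sigma(X))$, and \eqref{MAsigma} follows.

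The next step is a form of Alexandrov's theorem \cite{Al}. We give a proof, because we also need it on the sides of $N$. Suppose that $F$ is not differentiable at $B_0$. Then the convex function
\[
f(\rho)=\sigma(\rho)-B_0\cdot\rho+F(B_0)\ge0
\]
vanishes on a segment. Choose orthonormal coordinates $(s,y)$ and $a,b>0$ such that $f=0$ on $[-2a,2a]\times\{0\}$ and $[-2a,2a]\times(0,b]$ lies in the interior of $N$.

By convexity, $f(s,y)/y$ decreases to a finite limit $\varphi(s)$ as $y\downarrow0$. Given $s,s'\in(-2a,2a)$, write $s=\lambda s'+(1-\lambda)s''$ with $0<\lambda<1$ and $|s''|\le2a$. Then $f(s,y)\le\lambda f(s',y/\lambda)$, so $\varphi(s)\le\varphi(s')$. Hence $\varphi$ is constant on $(-2a,2a)$.

It follows that the convex functions $f_y(s,t)=f(s,yt)/y$ converge, as $y\downarrow0$, to a linear function on $(-2a,2a)\times(0,\infty)$. Their subgradients therefore converge uniformly to a single point on $X=[-a,a]\times[1,2]$, and $|\partial f_y(X)|\to0$. However, \eqref{MAsigma} gives
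\[
|\partial f_y(X)|=y^{-1}\big|\partial f([-a,a]\times[y,2y])\big|\ge2a/\kappa.
\]
This is a contradiction. So $F$ is differentiable everywhere, and a differentiable convex function is continuously differentiable.

Finally, suppose that $\sigma$ is affine on a segment of positive length. A subgradient $B$ at its midpoint would put the whole segment in $\partial F(B)$. Thus
\begin{equation}\label{nosub}
\text{$\sigma$ has no subgradient at the midpoint of a segment on which it is affine.}
\end{equation}
Subgradients exist at all interior points of $N$, so $\sigma$ is strictly convex there.
\end{proof}

Each interior point of $N$ now has the form $\nabla F(B)$, so it is attained by Lemma \ref{flat}. The boundary points are attained too. Indeed, $\sigma$ is continuous, and $Z(LQ;\rho\cdot x,\varepsilon L)\ge Z(LQ;\rho'\cdot x,\varepsilon L/2)$ when $\rho'$ is close to $\rho$.

Moreover, let $\rho$ be interior and let $\rho_L\in N_L$ tend to $\rho$. Apply \eqref{toruslower} to $\rho/(1-\delta)$ and let $\delta\to0$. This gives
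\begin{equation}\label{exact}
\liminf_{L\to\infty}L^{-2}\log T_L(\rho_L)\ge-\sigma(\rho).
\end{equation}

\section{Proof of Theorem \ref{shape}}

We follow the plan of \cite{CKP}. First we complement \eqref{localupper} with a lower bound.

\begin{lem}\label{lower}
Let $D'$ be a bounded open set whose boundary has measure zero. For all $u\in\Lip$ and $\varepsilon>0$,
\[
\liminf_{L\to\infty}L^{-2}\log Z(LD';u_L,\varepsilon L)\ge-I_{D'}(u).
\]
\end{lem}

\begin{proof}
Take small rational numbers $\delta,s>0$. Put $P_k=s(k+[0,1)^2)$ and $P'_k=P_k+\delta sk$, and let $\rho_k$ be the average of $\nabla u$ over $P_k$. Call $k$ \emph{good} if $P'_k\subset D'$ and $\osc_{P_k}(u-\rho_k\cdot x)\le\delta s/4$.

Apply Lemma \ref{glue}(a) to $u_L$, with $\ell=sL$ and $\gamma=\delta sL$, so that $Q_k=LP'_k$. The tolerance $C\gamma R/\ell$ is $O(\delta L)$, which is at most $\varepsilon L$ when $\delta$ is small. For good $k$ and large $L$,
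\[
Z(Q_k;(u_L)^k,\gamma/2)\ge Z(Q_k;\rho_k\cdot x,\gamma/5),
\]
and $\rho_k$ is attained. For the other $k$ we use $\log Z\ge-\xi$. So the lower limit in the lemma is at least
\[
-\sum_{k\text{ good}}s^2\sigma(\rho_k)-m\,\Big|D'\setminus\bigcup_{k\text{ good}}P'_k\Big|.
\]
Almost every point is both a point of differentiability of $u$ and a Lebesgue point of $\nabla u$. Hence, for fixed $\delta$, the squares in a bounded region that fail the oscillation condition have total area tending to $0$ with $s$. Also, $P'_k$ is within distance $O(\delta)$ of $P_k$ for the relevant $k$. Letting $s\to0$ and then $\delta\to0$, we see that the last display tends to $-I_{D'}(u)$.
\end{proof}

The function $\sigma$ can be affine on the sides of $N$, so uniqueness needs a separate argument. For smooth surface tensions see \cite{CKP,DS}.

\begin{lem}\label{unique}
The functional $I_D$ has exactly one minimizer in $\mathcal A$.
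\end{lem}

\begin{proof}
A minimizer exists because $\mathcal A$ is compact and $I_D$ is lower semicontinuous. Suppose that $u_1\ne u_2$ are minimizers. Then so is $u=(u_1+u_2)/2$, and $\sigma$ is affine on the segment $[\nabla u_1(x),\nabla u_2(x)]$ for almost every $x\in D$. This segment has positive length on a set $X\subset D$ of positive measure. By \eqref{nosub}, $\sigma$ has no subgradient at $\nabla u(x)$ for $x\in X$. So its one-sided derivative at $\nabla u(x)$ towards any interior point of $N$ is $-\infty$ \cite[Theorem 23.3]{Ro}.

Let $x_0\in D$ be a density point of $X$, and choose $c$ with $u^-(x_0)<c<u^+(x_0)$. The function $f=\max(u^-,\min(c,u^+))$ belongs to $\mathcal A$ and has gradient $0$ near $x_0$. The quotients
\[
t^{-1}\big(\sigma(\nabla u+t(\nabla f-\nabla u))-\sigma(\nabla u)\big),\qquad0<t\le1,
\]
are at most $2m$ and decrease as $t\downarrow0$. They tend to $-\infty$ on a set of positive measure. By monotone convergence, $I_D(u+t(f-u))<I_D(u)$ for small $t$, a contradiction.
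\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
For $0<\theta<1$ put $f=(1-\theta)u^*+\theta(u^-+u^+)/2$, so that $u^-<f<u^+$ in $D$. Let $D'$ be a finite union of open squares with closure in $D$.

Let $g_L^-$ and $g_L^+$ be the least and greatest admissible height functions. Lower the rounding of $u^+_L$ by a suitable multiple of $4$ of size $o(L)$, so that it is at most $g_L$ outside $D_L$. Its maximum with $g_L$ is admissible. Hence $g_L^+\ge u_L^+-o(L)$, and similarly $g_L^-\le u_L^-+o(L)$.

Each pattern counted by $Z(LD';f_L,\varepsilon L)$ comes from a height function $h$ with $|h-f_L|\le\varepsilon L+4$ on $\Lambda(LD')$. If $\varepsilon$ is small and $L$ is large, then $g_L^-\le h\le g_L^+$ on that set. So the admissible function $\max(g_L^-,\min(h,g_L^+))$ induces the same pattern. Lemma \ref{lower} now gives
\[
\liminf_{L\to\infty}L^{-2}\log Z_L\ge-I_{D'}(f)-m|D\setminus D'|.
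\]
Let $D'$ exhaust $D$, and then let $\theta\to0$. The right side tends to $-I_D(u^*)$.

All limits of admissible height functions lie in $\mathcal A$. Lemma \ref{upper} with $\mathcal C=\mathcal A$ gives the matching upper bound for $Z_L$. Finally, apply that lemma to the admissible functions with $\max_{D_L}|h-u_L^*|>\varepsilon L$, and to $\mathcal C=\{u\in\mathcal A:\max|u-u^*|\ge\varepsilon\}$. By Lemma \ref{unique} and lower semicontinuity, $\min_{\mathcal C}I_D>I_D(u^*)$. This proves the exponential bound.
\end{proof}

\section{Proof of Theorem \ref{hydro}}

In this section the environment is the Gamma environment, and $\Prob$ and $\E$ refer to all the randomness. Fix $\rho$ in the interior of $N$, and fix $\rho_L\in N_L$ tending to $\rho$.

Give the torus $G/L\Z^2$ independent Gamma weights and independent coins. Sample $H_0$ from the torus measure of slope $\rho_L$, with $H_0(0)=0$, and let $H_t$ be its evolution. By Lemmas \ref{renewal} and \ref{gamma}, the joint law of the weights and the matching is the same at all even times. This law is also invariant under $2\Z^2$. Hence, for even $t$,
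\begin{equation}\label{linear}
\E H_t(0)=t\,v_L,\qquad\text{where }v_L=\tfrac12\,\E H_2(0).
\end{equation}
We first show that $H_0$ is flat on every large scale, even when the torus is much larger than that scale.

\begin{lem}\label{meso}
For $\varepsilon>0$, $\ell\in4\Z$ and $L$ a multiple of $\ell$, put
\[
p(L,\ell)=\Prob\big(\osc_{\Lambda([0,\ell]^2)}(H_0-\rho\cdot x)>\varepsilon\ell\big).
\]
Then $\lim_{\ell\to\infty}\limsup_{L\to\infty}p(L,\ell)=0$.
\end{lem}

\begin{proof}
Choose $B$ with $\nabla F(B)=\rho$, and let $c$ be given by Lemma \ref{flat} for the unit square. Put
\[
\widetilde Y_\ell=Y([0,\ell]^2,B)+e^{c\ell^2}Y^\varepsilon([0,\ell]^2,B).
\]
Then $\ell^{-2}\log\widetilde Y_\ell\to F(B)$ almost surely. The convergence also holds in mean, since $|\log\widetilde Y_\ell|\le\xi([0,\ell]^2)+O(\ell^2)$ and $\ell^{-2}\xi([0,\ell]^2)$ is uniformly integrable. For the same reason, \eqref{exact} holds with $\E\log T_L(\rho_L)$ in place of $\log T_L(\rho_L)$.

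Cut the torus into $(L/\ell)^2$ squares of side $\ell$. Let $M$ be the number of squares on which $H_0-\rho\cdot x$ has oscillation greater than $\varepsilon\ell$. The vectors $J$ of these $(L/\ell)^2$ squares add up to $L^2\rho_L$. Restricting a matching to the squares therefore gives
\[
\E\big(e^{c\ell^2M}\mid\omega\big)\le\frac{e^{-L^2B\cdot\rho_L}}{T_L(\rho_L)}\prod_{\text{squares}}\widetilde Y,
\]
where each factor has the law of $\widetilde Y_\ell$. Take logarithms, apply Jensen's inequality, and average over $\omega$. Since $\E M=(L/\ell)^2p(L,\ell)$, we obtain
\[
c\,p(L,\ell)\le\ell^{-2}\E\log\widetilde Y_\ell-B\cdot\rho_L-L^{-2}\E\log T_L(\rho_L).
\]
As $L\to\infty$ and then $\ell\to\infty$, the upper limit of the right side is at most $F(B)-B\cdot\rho+\sigma(\rho)=0$.
\end{proof}

\begin{lem}\label{speed}
For $\rho\in N$, let $h_t^\rho$ be the evolution on the plane of the rounding of $\rho\cdot x$. Then $h_t^\rho(0)/t$ converges in probability to a constant $v(\rho)$, and $|v(\rho)-v(\rho')|\le\|\rho-\rho'\|$.
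\end{lem}

\begin{proof}
Lemma \ref{compare} gives $|h_t^\rho(0)-h_t^{\rho'}(0)|\le t\|\rho-\rho'\|+5$. So it suffices to prove convergence for interior $\rho$. Heights change by at most $2$ in each step, so we may also assume that $t$ is even.

Fix $\varepsilon>0$, put $\ell=12t$, and let $L$ be a large multiple of $\ell$. Couple the torus and the plane so that their initial weights and their coins agree in $[-6t,6t]^2$. By stationarity, outside an event of probability $2p(L,\ell)$, both $H_0-\rho\cdot x$ and $H_t-\rho\cdot x$ have oscillation at most $\varepsilon\ell$ on this square. In that case Lemma \ref{compare} gives
\begin{equation}\label{couple}
|H_t(x)-h_t^\rho(x)|\le12\varepsilon t+4\qquad\text{for }x=0\text{ and }x=x_1:=(4t,0).
\end{equation}
It follows that
\[
|h_t^\rho(x_1)-\rho\cdot x_1-h_t^\rho(0)|\le36\varepsilon t+8.
\]
The variables $h_t^\rho(0)$ and $h_t^\rho(x_1)$ are $O(t)$. They are independent, by Lemma \ref{compare}. So the variance of $h_t^\rho(0)$ is at most the mean square of the left side of the last display. Let $L\to\infty$, then $t\to\infty$, then $\varepsilon\to0$. Lemma \ref{meso} shows that the variance of $h_t^\rho(0)/t$ tends to $0$.

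Next, put $e_t=\E h_t^\rho(0)/t$. By \eqref{linear} and \eqref{couple},
\[
|e_t-v_L|\le12\varepsilon+O\big(p(L,12t)+1/t\big).
\]
For two even times $t$ and $t'$, let $L\to\infty$ through common multiples of $12t$ and $12t'$. Lemma \ref{meso} gives $\limsup_{t,t'\to\infty}|e_t-e_{t'}|\le24\varepsilon$. Thus $e_t$ converges.
\end{proof}

The passage from linear initial data to general initial data is the monotone scheme argument of Barles and Souganidis \cite{BS}. Related arguments for growth models appear in \cite{Re,Zh}.

\begin{proof}[Proof of Theorem \ref{hydro}]
Take rational $t_0\ge0$, $\tau>0$, $x_0\in\R^2$ and $\rho\in N$. Choose an even time within $O(1)$ of $Lt_0$ and an even face $x_L$ within $O(1)$ of $Lx_0$. Start a second run at that time, with the same weights and coins, from heights within $O(1)$ of $\rho\cdot(x-x_L)$. By Lemmas \ref{gamma}, \ref{compare} and \ref{speed}, its height at $x_L$ after $\lfloor L\tau\rfloor$ steps, divided by $L$, tends in probability to $\tau v(\rho)$.

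Every sequence of values of $L$ has a subsequence along which these countably many limits hold almost surely. Fix an outcome for which they hold. By (H2) and Lemma \ref{renewal}, the rescaled heights have locally uniform subsequential limits. Any such limit $u$ is Lipschitz, with $u(t,\cdot)\in\Lip$ and $u(0,\cdot)=u_0$. Comparing with the second runs by Lemma \ref{compare}, we obtain
\begin{equation}\label{sandwich}
\min_y\big(u(t_0,x_0+y)-\rho\cdot y\big)\le u(t_0+\tau,x_0)-\tau v(\rho)\le\max_y\big(u(t_0,x_0+y)-\rho\cdot y\big),
\end{equation}
where $y$ ranges over $[-\tau,\tau]^2$. By continuity, \eqref{sandwich} holds for all real values of the parameters.

Suppose that a smooth function $\phi$ touches $u$ from above at $(t_1,x_0)$, with $t_1>0$. Then $\rho=\nabla\phi(t_1,x_0)$ belongs to $N$, because $u(t_1,\cdot)\in\Lip$. The upper bound in \eqref{sandwich}, with $t_0=t_1-\tau$, gives
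\[
\phi(t_1,x_0)-\tau v(\rho)\le\phi(t_1,x_0)-\tau\,\partial_t\phi(t_1,x_0)+O(\tau^2).
\]
Hence $\partial_t\phi\le v(\nabla\phi)$ at that point. In the same way, the lower bound gives the reverse inequality for functions that touch $u$ from below. So $u$ is a viscosity solution of \eqref{HJ}.

For a Lipschitz Hamiltonian, this problem has at most one Lipschitz viscosity solution \cite{CL,Is}. Thus all the limits coincide, and the rescaled heights converge almost surely along the chosen subsequence. Since the original sequence was arbitrary, they converge in probability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gammaaztec}]
The initial height function in Lemma \ref{aztec} converges to $|p|-|q|$. By Lemmas \ref{gamma} and \ref{aztec}, the restriction of $h_n$ to $[-n,n]^2$ is the height function of a random tiling of the Aztec diamond of order $n$ in the Gamma environment. The corollary follows from Theorem \ref{hydro} with $L=n$.
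\end{proof}

\end{document}
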